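\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{organisation}{Organisation and notation}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}
\def\Zp{\mathbb Z_p}\def\Qp{\mathbb Q_p}
\def\g{\mathfrak g}\def\cL{\mathcal L}\def\cP{\mathcal P}\def\cG{\mathcal G}\def\cU{\mathcal U}
\def\bU{\mathbf U}\def\eps{\varepsilon}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\codim}{codim}

\begin{document}

\title[Zeta functions of semisimple Lie algebras]{The leading poles of zeta functions of semisimple Lie algebras over $\Zp$ and over $\Z$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the position and the order of the leading pole of the subalgebra zeta function of every semisimple Lie algebra over $\Zp$ or $\Z$ whose dimension exceeds an absolute constant. The prime, the simple factors and their forms are arbitrary. We obtain an asymptotic formula for the number of subrings of Lie rings such as $\mathfrak{sl}_n(\Z)$, and the least possible degree of subgroup growth of a $p$-adic analytic group of given large dimension.
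\end{abstract}

\maketitle

\section{Introduction}

Let $L$ be a Lie algebra over $\Zp$, free of rank $d$ as a module. Its \emph{zeta function}
\[
\zeta_L(s)=\sum_{\Lambda\le L}|L:\Lambda|^{-s}
\]
counts the subalgebras of finite index, and is rational in $p^{-s}$ by \cite{GSS}. Its largest real pole controls the growth of the number of subalgebras, and of the number of open subgroups in the associated $p$-adic Lie groups; see \cite{LS}. We call $L$ \emph{semisimple} if $\g=\Qp\otimes L$ is semisimple.

Dimension three is well understood. The two simple algebras were treated in \cite{dS,Kl03}, and Klopsch and Voll \cite{KV} expressed $\zeta_L(s)$ for every three-dimensional $L$ through a ternary quadratic form. They singled out the location of poles, and of the largest one above all, as a basic open problem. Since then Rossmann \cite{Ro} has computed the zeta function of $\mathfrak{gl}_2(\Zp)$ for almost all $p$, Shen and Voll \cite{SV} have dealt with the higher Heisenberg algebras, and Petschick and Reunbrouck \cite{PR} have studied the smallest poles of nilpotent and soluble algebras. We know of no published determination of the largest pole for a semisimple algebra of dimension greater than three; cf.\ \cite[p.~431]{LS} and the introduction of \cite{AKOV}.

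There is, however, a general lower bound. Every lattice between $p^{2m}L$ and $p^mL$ is a subalgebra, so the abscissa of convergence is at least
\[
\alpha_0(d)=\max_{0\le k\le d}\frac{k(d-k)}{d+k}=(3-2\sqrt2)d+O(1).
\]
This is recorded for arbitrary algebras in \cite{BS}; for earlier bounds of this kind see \cite{Kl00}, \cite[Theorem~5.6.6]{LS} and \cite{Is}. We show that in the semisimple case these subalgebras and their conjugates account for the whole growth.

Let $G$ be the adjoint group of a semisimple algebra $\g$, and $T$ a maximal $\Qp$-split torus of $G$. An element $\chi\in X_*(T)\otimes\R$ has $d$ real weights on $\g$, counted with multiplicity. Let $\rho(\chi)$ be the sum of the positive ones, and let $\cP$ be the polytope on which all weights are at most $1$. Write $c$ for the maximum of $\rho$ on $\cP$, and $f$ for the dimension of the set $\cP_0$ on which it is attained. Put
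\[
\alpha=\max_{0\le k\le d}\frac{k(d-k)+c}{d+k},\qquad b=f+t,
\]
where $t\in\{1,2\}$ is the number of integers $k$ attaining this maximum.

\begin{theorem}\label{main}
There is an absolute constant $d_0$ with the following property. For every prime $p$ and every semisimple $\Zp$-Lie algebra $L$ of dimension $d\ge d_0$, the largest real pole of $\zeta_L(s)$ lies at $s=\alpha$ and has order $b$. The number of subalgebras of index at most $p^N$ is $\asymp N^{b-1}p^{\alpha N}$.
\end{theorem}

The numbers $d,c,f$ are additive in direct sums. In the table, $E$ is an extension of $\Qp$ of degree $e$, the algebra $\Delta$ is a central division algebra of index $j$ over $E$, and the orthogonal algebras are split over $E$.

\begin{center}
\begin{tabular}{|c|c|c|c|}\hline
$\g$&$d$&$c$&$f$\\\hline
$\mathfrak{sl}_n(\Delta)$&$e(j^2n^2-1)$&$ej^2\lfloor n^2/4\rfloor$&$1$ for odd $n\ge3$, else $0$\\
$\mathfrak{sp}_{2n}(E)$&$en(2n+1)$&$en(n+1)/2$&$0$\\
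$\mathfrak{so}_{2n+1}(E)$, $n\ge4$&$en(2n+1)$&$en^2/2$&$0$\\
$\mathfrak{so}_{2n}(E)$, $n\ge5$&$en(2n-1)$&$en(n-1)/2$&$1$\\\hline
\end{tabular}
\end{center}

\begin{theorem}\label{groups}
Let $\cG$ be a uniform pro-$p$ group with semisimple Lie algebra $\g$, or a compact open subgroup of the group of rational points of a connected almost simple $\Qp$-group with Lie algebra $\g$. If $d\ge d_0$, then $\cG$ has $\asymp X^\alpha(\log X)^{b-1}$ open subgroups of index at most $X$.
\end{theorem}

The anisotropic case shows that the general lower bound is sharp.

\begin{corollary}\label{least}
For $d\ge d_0$, the least abscissa of convergence among all $d$-dimensional $\Zp$-Lie algebras is $\alpha_0(d)$. It is attained precisely when $\g$ is semisimple and anisotropic. The least degree of subgroup growth of a $d$-dimensional compact $p$-adic analytic group is also $\alpha_0(d)$.
\end{corollary}

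Now let $L$ be a Lie ring, additively isomorphic to $\Z^d$, with $\Q\otimes L$ semisimple. Consider the triples $\varsigma=(m,\chi,\mathbf k)$ in which $m\ge1$ is an integer, $\chi$ is a dominant coweight of the absolute root system with all weights at most $m$, and $\mathbf k$ is a sequence of integers $d\ge k_1\ge\dots\ge k_m\ge0$. Put
\[
h(\varsigma)=\rho(\chi)+\sum_ik_i(d-k_i),\quad N(\varsigma)=\sum_i(d+k_i),\quad
\alpha^*=\max_\varsigma\frac{h(\varsigma)+1}{N(\varsigma)}.
\]
The absolute Galois group of $\Q$ acts, through the Dynkin diagram, on the finite set of triples attaining the maximum. Let $b^*$ be the number of orbits.

\begin{theorem}\label{global}
If $d\ge d_0$, the number of subrings of $L$ of index at most $X$ is asymptotic to $CX^{\alpha^*}(\log X)^{b^*-1}$ for some $C>0$.
\end{theorem}

That some formula of this shape exists is due to du Sautoy and Grunewald \cite{dSG}; the theorem identifies the exponents. For $\mathfrak{sl}_n(\Z)$ only $m=1$ matters, and
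\[
\alpha^*=\max_k\frac{k(d-k)+\lfloor n^2/4\rfloor+1}{d+k},\qquad d=n^2-1.
\]
Here $b^*$ is the number of maximising $k$ if $n$ is even, and twice that number if $n$ is odd.

\medskip\noindent Three remarks are in order.

\smallskip\noindent 1. The constant $d_0$ is effective but very large. Some restriction is necessary: the simple algebras of dimension three have abscissa $1$, which is larger than $\alpha$. We do not determine the abscissa in small cases such as $\mathfrak{sl}_3(\Zp)$. On the other hand, the simple factors need not have large rank. For example, the results apply to $\mathrm{SL}_2(\mathfrak o)$ when the $p$-adic ring $\mathfrak o$ has large degree, and to large powers of $\mathfrak{sl}_2(\Zp)$.

\smallskip\noindent 2. The main ingredient is Proposition~\ref{stab}: a lattice which is nearly closed under the bracket, and has nearly the volume of $L$, is close to a conjugate of $L$. The constant in this estimate is independent of $\g$ and $p$. Its proof uses the work of Kempf \cite{Ke} and of Kempf and Ness \cite{KN}.

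\smallskip\noindent 3. Generating a commutator from few elements goes back to Sims \cite{Si}. Our use of such elements follows the container method \cite{BMS,ST}, and the choice of containers follows Ekeland's variational principle. The tangent space argument in Lemma~\ref{span} is familiar from the study of slice rank \cite{CM}. Inequalities like Lemma~\ref{vol}, for subspaces, appear in \cite{ANS,CKR}.

\begin{organisation}
Section~\ref{prelim} collects estimates for lattices. Section~\ref{approx} proves the stability result, and Section~\ref{count} contains two counting arguments. Theorem~\ref{main} is proved in Section~\ref{proof}, and the other results in Section~\ref{appl}.

We assume throughout that $d$ exceeds a suitable absolute constant. The constants in $O(\cdot)$, and $\gamma>0$, are absolute. Those in $O_L(\cdot)$, $\ll$ and $\asymp$ may depend on $L$, and hence on $p$ and $d$. We write $v_p$ for the $p$-adic valuation and $\kappa$ for the Killing form.
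\end{organisation}

\section{Preliminaries on lattices}\label{prelim}

Lattices are $\Zp$-lattices of full rank in $\g$. We set
\begin{gather*}
e(U,V)=\log_p|U:U\cap V|,\qquad \dist(U,V)=e(U,V)+e(V,U),\\
\ell(U)=e(L,U)-e(U,L).
\end{gather*}
The function $e$ satisfies the triangle inequality. For the duals with respect to $\kappa$ we have $e(U,V)=e(V^*,U^*)$ and $\ell(U^*)=-\ell(U)+O_L(1)$. The span $[U,V]$ of the brackets of two lattices is again a lattice. The orbit $\cL=G(\Qp)L$ consists of subalgebras $M$ with $\ell(M)=0$ and $M\subseteq M^*$.

We say that $U$ has \emph{type} $a_1\le\dots\le a_d$ relative to $V$ if $U=\bigoplus p^{a_j}\Zp y_j$ for some basis $(y_j)$ of $V$. There are $\asymp p^{\sum_{i<j}(a_j-a_i)}$ lattices of a given type. For $N\ge1$, the \emph{mass} of a family of lattices is the sum of $p^{-\alpha\ell(\Lambda)}$ over its members $\Lambda\subseteq L$ with $\ell(\Lambda)\le N$.

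Since $0\le c\le d/2$, both $\alpha$ and $\beta:=\alpha-c/d$ equal $(3-2\sqrt2)d+O(1)$. For integers $0\le k\le\nu\le d$ put
\[
\eps(k,\nu)=\alpha k+\beta\nu-k(\nu-k).
\]
By the definition of $\alpha$ we have $\eps(k,d)\ge0$, with equality for exactly $t$ values of $k$. We call these \emph{optimal}; they are $(\sqrt2-1)d+O(1)$. Moreover
\begin{align}
\eps(k,\nu)&\ge\tfrac d{10}\min(\nu,d-\nu),\label{E1}\\
\eps(k,d)&\ge d^2/50\quad\text{if $k\le d/4$ or $k\ge3d/4$.}\label{E2}
\end{align}
For \eqref{E1}, note that the expression for $\eps$ is affine in $\nu$, non-negative at $\nu=0$ and $\nu=d$, and at least $\beta d/2-(d/2-\alpha)^2/4\ge d^2/20$ at $\nu=d/2$. For \eqref{E2}, complete the square in $k$.

\begin{lemma}\label{sandwich}
Let $P,Q$ be lattices, and put $\sigma(P,Q)=\min_{m\ge0}\dist(Q,p^mP)$. The lattices $\Lambda$ with $e(\Lambda,P)+e(Q,\Lambda)\le\eta$ have mass $\ll N^{t-1}p^E$, where
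\[
E=\beta\ell(Q)-(\alpha+\beta)\ell(P)-\tfrac d{20}\bigl(e(P,L)+\sigma(P,Q)\bigr)+O(d\eta).
\]
\end{lemma}

\begin{proof}
There are $\ll p^{d\eta}$ possibilities for the pair $A=(P+\Lambda)\cap L$, $C=Q\cap\Lambda$. Fix it, and let $(\nu_i)$ be the conjugate of the partition describing $A/C$. By Birkhoff's formula \cite{Bu}, the number of $\Lambda$ between $C$ and $A$ for which $A/\Lambda$ has conjugate partition $(k_i)$ is $\ll p^{\sum k_i(\nu_i-k_i)}$, with a constant depending only on $d$. Their mass is therefore
\begin{equation}\label{birk}
\ll p^{\beta\ell(C)-(\alpha+\beta)\ell(A)-\sum_i\eps(k_i,\nu_i)}.
\end{equation}
We have $\sum_i\min(\nu_i,d-\nu_i)=\dist(C,p^mA)$, where $m$ is the number of $\nu_i$ exceeding $d/2$. By \eqref{E1}, half of $\sum\eps(k_i,\nu_i)$ is at least $\frac d{20}\sigma(A,C)$.

The other half is used to sum over $(k_i)$. This monotone sequence is determined by the multiplicities of the values $0,\dots,d$ in the range where $\nu_i>0$, and their sum is fixed. The multiplicities of non-optimal values give convergent geometric series. Those of optimal values are at most $N$, and leave $\ll N^{t-1}$ choices.

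Finally $\ell(A)\ge\ell(P)+e(P,L)-\eta$ and $\ell(C)\le\ell(Q)+\eta$, while $\sigma(A,C)\ge\sigma(P,Q)-e(P,L)-2\eta$. As $\alpha+\beta\ge d/10$, the lemma follows.
\end{proof}

Let $K$ be the stabiliser of $L$ in $G(\Qp)$. We use two standard consequences of the Cartan decomposition \cite{Ti}. First, $G(\Qp)$ is the union of the sets $\Xi\chi(p)\Xi$, $\chi\in X_*(T)$, for some compact set $\Xi$. Second, $K\chi(p)L$ consists of $\asymp p^{\rho(\chi)}$ lattices. A lattice in $\Xi\chi(p)\Xi L$ has type equal to the weights of $\chi$, up to $O_L(1)$. Write $u_m(\chi)$ for the sum of $\max(0,w-m)$ over the weights $w$ of $\chi$.

\begin{lemma}\label{gauge}
Let $m,u\ge0$. Then $\rho(\chi)\le cm+O(\sqrt d\,u_m(\chi))$. The number of $M\in\cL$ with $e(p^mM,L)\le u$ is $\ll(m+1)^fp^{cm+O(\sqrt d\,u)}$.
\end{lemma}

\begin{proof}
The case $m=0$ is clear, since $u_0=\rho$. Let $m>0$, and enlarge $T$ to a maximal torus defined over $\Qp$. In its real cocharacter space, let $\chi'$ be the point nearest to $\chi$ at which all roots are at most $m$. It is fixed by the Galois group, so $\chi'\in m\cP$.

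We have $\chi-\chi'=\sum x_\varphi\varphi^\vee$ with $x_\varphi\ge0$, where $\varphi$ runs over the roots with $\varphi(\chi')=m$. The sum of two such roots is neither a root nor zero, so their inner products are non-negative. Hence
\[
u_m(\chi)\ge\sum_\varphi\varphi(\chi-\chi')\ge2\sum_\varphi x_\varphi.
\]
The function $\rho$ is a norm. Also $\rho(\varphi^\vee)=O(\sqrt d)$, because only $O(\sqrt d)$ roots are not orthogonal to $\varphi$. Thus $\rho(\chi)\le\rho(\chi')+O(\sqrt d\,u_m(\chi))$, which gives the first claim.

For the second we sum $p^{\rho(\chi)}$ over the integral $\chi$ with $u_m(\chi)\le u+O_L(1)$. As $\rho$ is piecewise linear, $cm-\rho(\chi')\gg r$, where $r$ is the distance from $\chi'$ to $m\cP_0$. There are $\ll(m+1)^f(r+u+1)^d$ integral points within distance $r+O_L(u+1)$ of $m\cP_0$. Summing over $r$ gives the bound.
\end{proof}

Put $\omega(x,y,z)=\kappa([x,y],z)$; this form is alternating. A triple $\bU=(U_1,U_2,U_3)$ of lattices is \emph{admissible} if $\omega(U_1,U_2,U_3)\subseteq\Zp$, that is, if $U_1\subseteq[U_2,U_3]^*$. Its \emph{defect} is $\delta(\bU)=\sum\ell(U_i)$.

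Fix an embedding $\Qp\to\mathbb C$ and a compact real form of $\mathbb C\otimes\g$. In a basis of this form which is orthonormal for $-\kappa$, the structure constants $\mu_{ijk}$ are real and alternating, and
\begin{equation}\label{iso}
\sum_{j,k}\mu_{ijk}\mu_{i'jk}=\delta_{ii'}.
\end{equation}

\begin{lemma}\label{vol}
Admissible triples satisfy $\delta(\bU)\ge-O_L(1)$. Equivalently, $\ell([U,V])\le\ell(U)+\ell(V)+O_L(1)$ for all lattices $U,V$.
\end{lemma}

\begin{proof}
By \eqref{iso} the moment map of $\mathrm{SL}_d^3$ vanishes at the tensor $(\mu_{ijk})$, so its orbit is closed \cite{KN}. Hence some homogeneous invariant $F$ with integer coefficients, of degree $nd>0$ say, does not vanish at $\omega$. Evaluated in bases of the $U_i$, it has valuation $n\delta(\bU)+O_L(1)$. For an admissible triple this valuation is non-negative.
\end{proof}

\section{Approximate subalgebras}\label{approx}

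\begin{proposition}\label{stab}
For a lattice $U$ put $\phi(U)=|\ell(U)|+e([U,U],U)$. Then there is $M\in\cL$ with
\[
\dist(U,M)\le1200\,\phi(U)+O_L(1).
\]
\end{proposition}

\begin{proof}
Put $\tau=1+1/\log d$, so that $\|a\|_1\le3\|a\|_\tau$ on $\R^d$. We may assume that the type $a$ of $U$ relative to $L$ has the least $\tau$-norm in the $G(\Qp)$-orbit of $U$. It suffices to prove $\|a\|_\tau\le400\phi(U)+O_L(1)$. Suppose that $\|a\|_\tau-400\phi(U)\to\infty$ along a sequence of such lattices.

\medskip\noindent\emph{Step 1: passage to filtrations.} Put $R=\|a\|_\tau$, and let $a'\le a$ be the type of $U+[U,U]$. Along a subsequence, $a/R\to w$ and $a'/R\to w'$, and bases of $L$ adapted to the two lattices converge to bases $(y_j)$ and $(y'_j)$. Let $F_r$ be the span of the $y_j$ with $w_j\le r$, and define $F'_r$ likewise. Then
\begin{equation}\label{filt}
F_r\subseteq F'_r,\qquad[F_r,F_{r'}]\subseteq F'_{r+r'},\qquad
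\Bigl|\sum w_j\Bigr|+\sum(w_j-w'_j)\le\tfrac1{400}.
\end{equation}
Put $z_j=\operatorname{sgn}(w_j)|w_j|^{\tau-1}$. Then $|z_j|\le1$ and $\sum z_jw_j=1$. For each $j$ with $w_j<w_{j+1}$, put $c_j=z_{j+1}-z_j>0$ and $v_j=y_1\wedge\dots\wedge y_j$.

Fix $g\in G(\Qp)$. Replacing $U$ by $gU$ changes $a$ by a bounded amount and preserves $\sum a_j$. Far along the sequence, it changes $a_1+\dots+a_j$ by $v_p(gv_j)$ for each $j$ as above, the valuation being taken relative to $\bigwedge^jL$. By partial summation, $\|a\|_\tau^\tau$ changes by
\[
\tau R^{\tau-1}\Bigl(-\sum c_jv_p(gv_j)+o(1)\Bigr).
\]
Minimality therefore gives $\sum c_jv_p(gv_j)\le0$ for all $g\in G(\Qp)$.

\medskip\noindent\emph{Step 2: a balanced Hermitian form.} Let $\chi$ be a cocharacter of $G$ defined over $\Qp$, and $m_j(\chi)$ the least weight of $\chi$ occurring in $v_j$. Taking $g=\chi(p^n)$ with $n\to\infty$ gives $\sum c_jm_j(\chi)\le0$. Every such $\chi$ is conjugate into $T$, and only finitely many sets of $T$-weights can occur. So these inequalities, together with $c_j\ge0$, define a rational polyhedral cone, and $(c_j)$ is a limit of rational points of this cone.

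Scale such a point to be integral, and form the corresponding tensor product of powers of the $v_j$. No cocharacter over $\Qp$ drives this vector to $0$. By Kempf's rationality theorem \cite[\S4]{Ke}, its orbit closure does not contain $0$. By \cite{KN}, the moment map takes arbitrarily small values on its $G(\mathbb C)$-orbit.

We translate $F$ and $F'$ simultaneously by elements of $G(\mathbb C)$ and pass to a limit in the flag varieties. This gives filtrations of $\mathbb C\otimes\g$, again called $F$ and $F'$, which satisfy \eqref{filt} and for which
\begin{equation}\label{moment}
\sum c_j\tr(\Pi_j\ad x)=0\quad\text{for all }x.
\end{equation}
Here $\Pi_j$ is the orthogonal projection onto the $j$-dimensional member of $F$, for the Hermitian form given by the compact real form.

Let $W$ and $W'$ be the Hermitian operators with eigenvalues $w_j$ and $w'_j$ whose spectral filtrations are $F$ and $F'$. Since $F_r\subseteq F'_r$, we have $W'\le W$. The operator $Z=z_d-\sum c_j\Pi_j$ satisfies $\|Z\|\le1$ and $\tr(WZ)=1$. By \eqref{moment} it is orthogonal to $\ad\g$.

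\medskip\noindent\emph{Step 3: the estimate.} Regard the bracket $\mu$ as a vector in the Hilbert space of linear maps $\g\otimes\g\to\g$ over $\mathbb C$. A Hermitian operator $X$ acts on this space in three commuting ways, by $X^{(1)}$ and $X^{(2)}$ on the inputs and by $X^{(3)}$ on the output. By \eqref{iso}, $\langle X^{(i)}\mu,\mu\rangle=\tr X$. Put
\[
\partial X=(X^{(1)}+X^{(2)}-X^{(3)})\mu,\qquad
\mathcal C(X)=\sum_kA_kXA_k^{\mathrm t},\quad A_k=(\mu_{ijk})_{ij}.
\]
The map $\mathcal C$ is completely positive and unital, so it is a contraction for the operator norm. It commutes with transposition. Expanding in coordinates gives
\[
\langle\partial X,\partial W\rangle=\tr\bigl(W(3X+2\mathcal C(X^{\mathrm t})-4\mathcal C(X))\bigr).
\]
Split $Z=Z_++Z_-$ into its symmetric and antisymmetric parts. The Jacobi identity and the orthogonality to $\ad\g$ give
\[
2\,\mathcal C(Z_-)_{ii'}=\sum_k\mu_{ii'k}\sum_{j,j'}\mu_{jj'k}(Z_-)_{jj'}=0.
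\]
Hence $X=(3-2\mathcal C)^{-1}Z_++\frac13Z_-$ satisfies $\|X\|\le2$ and $\langle\partial X,\partial W\rangle=\tr(WZ)=1$.

For $Y\ge0$ and all $i,j$ we have $\|(Y^{1/2})^{(i)}X^{(j)}\mu\|^2\le4\tr Y$. Therefore
\begin{equation}\label{pos}
\langle Y^{(i)}\partial X,\partial X\rangle\le36\tr Y.
\end{equation}
Put $H=W^{(1)}+W^{(2)}-W'^{(3)}$, so that $\partial W=H\mu-(W-W')^{(3)}\mu$. The second inclusion in \eqref{filt} says that $H\mu=|H|\mu$. Also
\begin{gather*}
\langle H\mu,\mu\rangle=2\tr W-\tr W'\le\tfrac1{400},\\
|H|\le|W|^{(1)}+|W|^{(2)}+|W'|^{(3)},\qquad 2\tr|W|+\tr|W'|\le10.
\end{gather*}
The Cauchy--Schwarz inequality and \eqref{pos} now give
\[
1\le|\langle\partial X,|H|\mu\rangle|+|\langle\partial X,(W-W')^{(3)}\mu\rangle|
\le6\sqrt{10/400}+6/400<1,
\]
a contradiction.
\end{proof}

\section{Robust triples and random bases}\label{count}

\subsection{Robust triples}
We first show that a bilinear map which does not collapse on large subspaces is spanned by few elements.

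\begin{lemma}\label{span}
Let $\lambda\ge1$ and $n=\lceil3\lambda+2\sqrt d\rceil$. Suppose that a bilinear map $\psi:\Qp^d\times\Qp^d\to\Qp^d$ satisfies
\[
\codim\langle\psi(E,E')\rangle\le\lambda(\codim E+\codim E')
\]
for all subspaces $E,E'$. Then $\psi(S,S')$ spans $\Qp^d$ for some $n$-tuples $S,S'$.
\end{lemma}

\begin{proof}
Suppose not. By linear algebra over the function field, there is a non-zero polynomial map $\xi$, from pairs $(S,S')$ to linear forms, such that $\xi(S,S')$ annihilates $\psi(S,S')$. Choose a rational point at which both the rank $r$ of the bilinear form $B=\xi\circ\psi$ and the rank $m$ of the differential of $\xi$ are maximal. The values of $\psi$ span, so $r\ge1$.

Since $r$ is maximal, every linear form in the image of the differential annihilates $\psi(E,E')$, where $E$ and $E'$ are the two kernels of $B$. Thus $m\le\min(d,2\lambda r)$.

The fibre of $\xi$ through our point has codimension $m$ there, and lies in the variety $B(S,S')=0$. Stratify this variety by the rank $i$ of $S$ modulo $E$. Its codimension is
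\[
\min_{i\le\min(r,n)}\bigl((r-i)(n-i)+in\bigr)\ge\tfrac34n\min(r,n).
\]
So $n\le8\lambda/3$ or $n^2\le4d/3$, and both are false.
\end{proof}

Call a pair of lattices $(V,V')$ \emph{$\lambda$-robust} if all sublattices $\tilde V\subseteq V$ and $\tilde V'\subseteq V'$ satisfy
\[
|[V,V']:[\tilde V,\tilde V']|\le\bigl(|V:\tilde V|\,|V':\tilde V'|\bigr)^\lambda.
\]

\begin{lemma}\label{pairs}
Let $\lambda$ and $n$ be as in Lemma~\ref{span}, and let $H,H'$ be lattices. Consider the $\lambda$-robust pairs with $V\subseteq H$, $V'\subseteq H'$ and $|H:V||H':V'|\le p^j$. They give rise to $\ll p^{nj}$ lattices $[V,V']$, uniformly in $H$ and $H'$.
\end{lemma}

\begin{proof}
In bases of $V$, $V'$ and $[V,V']$, the bracket becomes a bilinear map $\psi$ on $\Zp^d$ with
\[
|\Zp^d:\langle\psi(\tilde V,\tilde V')\rangle|\le\bigl(|\Zp^d:\tilde V||\Zp^d:\tilde V'|\bigr)^\lambda.
\]
The maps with this property form a compact set. Each satisfies the hypothesis of Lemma~\ref{span}, as one sees by taking $\tilde V=(E\cap\Zp^d)+p\Zp^d$, and $\tilde V'$ likewise.

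By compactness, a proportion $\gg1$ of the pairs $(S,S')\in V^n\times V'^n$ have brackets generating a sublattice of bounded index in $[V,V']$. These pairs fill a proportion $\gg p^{-nj}$ of $H^n\times H'^n$. Each pair arises in this way from boundedly many lattices $[V,V']$.
\end{proof}

From now on $\lambda=\lceil d^{2/3}\rceil$. An admissible triple $\bU$ is \emph{robust} if
\[
\delta(\bU)\le\delta(\bU')+\lambda\sum_ie(U_i,U'_i)\quad\text{for all admissible }\bU'.
\]
This property is preserved by $G(\Qp)$, and by scaling the three lattices with scalars of product $1$.

\begin{proposition}\label{triples}
There are $\ll p^{O(\lambda r)}$ robust triples with $\sum\dist(U_i,L)\le r$.
\end{proposition}

\begin{proof}
Given such a triple, choose lattices $V\subseteq U_2\cap L$ and $V'\subseteq U_3\cap L$ minimising
\[
2\ell(V)+2\ell(V')-\ell([V,V']).
\]
By Lemma~\ref{vol} this quantity is at least $\ell(V)+\ell(V')-O_L(1)$. At $(U_2\cap L,U_3\cap L)$ it is at most $2r$. So the minimum exists, and both $\ell(V)+\ell(V')$ and $\ell([V,V'])$ are at most $2r+O_L(1)$.

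By minimality $(V,V')$ is $2$-robust. Lemma~\ref{pairs} leaves $\ll p^{O(\sqrt d\,r)}$ possibilities for $H_1=[V,V']^*$. This lattice contains $U_1$, with index $\ll p^{3r}$. Construct $H_2$ and $H_3$ in the same way, and fix all three.

Robustness implies $U_1=[U_2,U_3]^*$. Comparing $\bU$ with the triples $([\tilde U_2,\tilde U_3]^*,\tilde U_2,\tilde U_3)$ for sublattices $\tilde U_i\subseteq U_i$ shows that $(U_2,U_3)$ is $(\lambda+1)$-robust. Lemma~\ref{pairs}, applied to $H_2$ and $H_3$, leaves $\ll p^{O(\lambda r)}$ possibilities for $U_1$. The same holds for $U_2$ and $U_3$.
\end{proof}

\subsection{Random bases}
For $x\in\g$ and $M\in\cL$ put $r_M(x)=e([x,M]+M,M)$. Put $q=\lfloor d/4\rfloor$.

\begin{lemma}\label{random}
Let $x\in\g$ and $M\in\cL$. Let $(y_j)$ be a Haar-random basis of $M$, with dual basis $(\xi_j)$ of $M^*$. Each of the following events has probability $\ll p^{-d\,r_M(x)/1200}$.
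\begin{enumerate}
\item[(a)] $\omega(x,y_i,\xi_j)\in\Zp$ for all $i\le q$ and $j>d-q$.
\item[(b)] $\omega(x,y_i,y_j)\in\Zp$ for all $i,j\le q$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may take $M=L$. Let $p^{s_1}\ge\dots\ge p^{s_d}$ be the absolute values of the elementary divisors of $\Omega=\omega(x,\cdot,\cdot)$ on $L$, with values below $1$ replaced by $1$. Then $\sum s_i=r_L(x)+O_L(1)$. Let $n\le d/100$ be maximal with $s_{8n-7}>0$; if there is no such $n$, there is nothing to prove.

We choose $u_i,u'_i\in L$ for $i=1,\dots,n$ in turn. The vectors of $L$ orthogonal to all earlier choices, under both $\kappa$ and $\Omega$, form a summand of corank at most $4(i-1)$. It therefore contains two vectors on which $|\Omega|\ge p^{s_{8i-7}}$. In their span, choose $u_i,u'_i$ with $\kappa(u_i,u'_i)=0$ and generating a sublattice of index at most $2$. Then
\begin{equation}\label{prod}
\prod_i|\Omega(u_i,u'_i)|\gg p^{r_L(x)/101}.
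\end{equation}

For (a), choose a basis $(b_j)$ of $L$ such that $b_1,\dots,b_n$ span the same space as the $u_i$, and the dual vectors $b^*_{n+1},\dots,b^*_{2n}$ span the same space as the $u'_i$. This is possible because the two spaces are orthogonal under $\kappa$. Let $B$ be the matrix of $\Omega$ on these two systems. Let $Y$ and $Y^\vee$ be the modules spanned by the $b_j$ and by the $b_j^*$ with $j>2n$.

Choose $z_i\in Y$ and $\eta_i\in Y^\vee$ independently and uniformly. Apply to the random basis the automorphism
\[
\Bigl(1+\sum_i\kappa(\cdot,b^*_{n+i})z_i\Bigr)\Bigl(1+\sum_i\kappa(\cdot,\eta_i)b_i\Bigr)
\]
of the module $L$. This does not change its distribution. The automorphism sends $y\in Y$ to $y+\sum\kappa(y,\eta_i)b_i$. Its contragredient sends $\xi\in Y^\vee$ to $\xi-\sum\kappa(z_i,\xi)b^*_{n+i}$.

Condition on the original basis. The modules $Y\cap\langle y_i:i\le q\rangle$ and $Y^\vee\cap\langle\xi_j:j>d-q\rangle$ are summands of rank at least $q-2n$. Put $q'=\lfloor(q-2n)/2\rfloor$ and take $q'$ basis vectors from each. The event for the new basis implies that
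\begin{equation}\label{ricc}
X'BX+X'C_1+C_2X+C_0\quad\text{is integral.}
\end{equation}
Here the $C_i$ are fixed, and $X$, $X'$ are independent uniform matrices over $\Zp$, with $q'$ columns and $q'$ rows respectively.

For (b), let $b_1,\dots,b_{2n}$ span the same space as all the $u_i$ and $u'_i$, and let $B$ be the matrix of $\Omega$ on them. Apply $1+\sum_{i\le2n}\kappa(\cdot,\eta_i)b_i$, and use two disjoint sets of $q'$ basis vectors of $Y\cap\langle y_i:i\le q\rangle$. We again obtain \eqref{ricc}.

An affine congruence has no more solutions than its homogeneous part. Using this first for $X'$ and then for $X$, we bound the probability of \eqref{ricc} by the probability that $X'BX$ is integral. Let $I$ be the finite group generated by the columns of $B$ modulo integral vectors. The columns of $BX$ generate a given subgroup $J\le I$ with probability at most $(|J|/|I|)^{q'}$. In that case $X'BX$ is integral with probability $|J|^{-q'}$. There are at most $|I|^{2n}$ subgroups, so the probability is at most
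\[
|I|^{2n-q'}\le|I|^{-d/11}.
\]
Finally $|I|\ge|\det B|_p\gg p^{r_L(x)/101}$ by \eqref{prod}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

For a subalgebra $\Lambda$ of finite index in $L$ put
\[
D(\Lambda)=\min_{M\in\cL,\ m\ge0}\bigl(e(\Lambda,p^mM)+e(p^{2m}M,[\Lambda,\Lambda])\bigr).
\]
The upper bound in Theorem~\ref{main} comes from the following estimate.

\begin{proposition}\label{key}
The subalgebras with $D(\Lambda)=D$ have mass $\ll N^bp^{-\gamma dD}$.
\end{proposition}

\begin{proof}
For each $\Lambda$ fix a minimising pair $(M,m)$. By Lemma~\ref{vol}, $D\le\ell([\Lambda,\Lambda])\ll N$. Since $md\le\ell(\Lambda)+D$, also $m\ll N$. The triple
\[
\Lambda_1=\Lambda_2=p^{-m}\Lambda,\qquad\Lambda_3=p^{2m}[\Lambda,\Lambda]^*
\]
is admissible, and $e(\Lambda_i,M)\le D+O_L(1)$. Let $R$ be the largest value of $r_M$ on $\Lambda_1\cup\Lambda_3$. We distinguish two cases.

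\medskip\noindent\emph{Case} $R\le d^{1/10}D$. We begin by enlarging the triple to an admissible one of small defect. Put $n_0=\lceil\sqrt d\rceil$. Let $S_i$ be spanned by the $n_0$ largest vectors in a basis of $\Lambda_i$ adapted to $M$. Then $\Lambda_i\subseteq S_i+p^{-\theta}M$ with $0\le\theta\le D/\sqrt d+O_L(1)$. For $\{i,j,k\}=\{1,2,3\}$ put
\[
E_i=M\cap[S_j+M,S_k+M]^*.
\]
For each generator $x$ of $S_j$, the module $[x,S_k+M]$ contains $[x,M]$ with index $\ll p^D$. Hence $\ell(E_i)\le n_0(2R+D)+O_L(1)$.

The triple $(\Lambda_i+p^{2\theta}E_i)_i$ is admissible, because its members lie in the lattices $p^{-\theta}(S_i+M)$. Its defect is at most $O(d^{3/5}D)+O_L(1)$. After rescaling, it contains $(\Lambda,\Lambda,[\Lambda,\Lambda]^*)$.

Now choose an admissible triple $\bU$ minimising $\delta(\bU)+\lambda\eta$, where
\[
\eta=e(\Lambda,U_1)+e(\Lambda,U_2)+e([\Lambda,\Lambda]^*,U_3).
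\]
The minimum exists by Lemma~\ref{vol}, and $\bU$ is robust by the triangle inequality. Comparison with the triple just constructed gives
\begin{equation}\label{eta}
\eta\le O(d^{-1/15}D)+O_L(1).
\end{equation}
Put $P=U_1\cap U_2$ and $Q=U_3^*$. Then $[P,P]\subseteq Q$ and $e(\Lambda,P)+e(Q,[\Lambda,\Lambda])\le\eta$. Define
\[
\delta'=2\ell(P)-\ell(Q)=\delta(\bU)+\dist(U_1,U_2)+O_L(1),\qquad w=|\delta'|+\sigma(P,Q).
\]
By Lemma~\ref{vol}, $\delta'\ge\dist(U_1,U_2)-O_L(1)$.

Let $n\ge0$ attain the minimum defining $\sigma(P,Q)$. Then $|\ell(P)-nd|\le w$, and the lattice $U=p^{-n}P$ has $e([U,U],U)\le e(Q,p^nP)\le w$. Proposition~\ref{stab} provides $M'\in\cL$ such that $\bU$ is within distance $O(w)+O_L(1)$ of
\[
(p^nM',\,p^nM',\,p^{-2n}M').
\]
The definition of $D$ gives $D\le\eta+O(w)+O_L(1)$. Together with \eqref{eta}, this yields
\begin{equation}\label{Dw}
D\le O(w)+O_L(1),\qquad\eta\le O(d^{-1/15}w)+O_L(1).
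\end{equation}
Also $nd\le\ell(P)+w\le N+\eta+w$, so $n\ll N+w$.

Fix $n$, $w$ and $v=e(P,L)$. We count in three stages.
\begin{itemize}
\item By Lemma~\ref{gauge} there are $\ll(n+1)^fp^{cn+O(\sqrt d(v+w))}$ choices for $M'$.
\item By Proposition~\ref{triples} there are then $\ll p^{O(\lambda w)}$ choices for $\bU$.
\item By Lemma~\ref{sandwich} and \eqref{Dw}, the subalgebras belonging to $\bU$ have mass
\[
\ll N^{t-1}p^{-cn-d(v+w)/20+O(d^{14/15}w)}.
\]
\end{itemize}
In the last line we used
\[
\beta\ell(Q)-(\alpha+\beta)\ell(P)=-\beta\delta'-\tfrac cd\,\ell(P)=-\beta\delta'-cn+O(w).
\]
The product of the three bounds is $\ll N^{t-1}(n+1)^fp^{-d(v+w)/30}$. Sum over $n\ll N+w$, over $v\ge0$, and over the $w$ permitted by \eqref{Dw}. The result is $\ll N^bp^{-\gamma dD}$.

\medskip\noindent\emph{Case} $R>d^{1/10}D$. Fix $(M,m)$, put $u=e(p^mM,L)$, and let $\Sigma$ be the mass of the subalgebras concerned. Lemma~\ref{sandwich}, with $P=p^mM$ and $Q=p^{2m}M$, gives
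\begin{equation}\label{first}
\Sigma\ll N^{t-1}p^{-cm-du/20+O(dD)}.
\end{equation}
We derive a second bound. Let $a$ be the type of $\Lambda$ relative to $M$. Obtain $a'$ by moving each $a_j$ to the nearest point of $[m,2m]$, so that $\|a-a'\|_1\le D$. For $1\le i\le m$ let $k_i$ be the number of $j$ with $a'_j\ge m+i$. The set of all lattices of type $a$ has mass
\begin{equation}\label{type}
\ll p^{\sum_{i<j}(a_j-a_i)-\alpha\sum a_j}=p^{-cm-\sum_i\eps(k_i,d)+O(dD)}.
\end{equation}
Put $\theta=\max(0,\,a_q-m,\,2m-a_{d+1-q})$. Since $a$ is monotone, $a_q-a'_q$ and $a'_{d+1-q}-a_{d+1-q}$ are at most $2D/d$. So at least $\theta-2D/d$ of the $k_i$ lie outside $(d/4,3d/4)$. By \eqref{E2},
\begin{equation}\label{theta}
\sum_i\eps(k_i,d)\ge d^2\theta/50-O(dD).
\end{equation}

A uniformly random lattice of type $a$ is $\bigoplus p^{a_j}\Zp y_j$ for a Haar-random basis $(y_j)$ of $M$. Suppose that it is one of our subalgebras. Then $p^\theta y_i\in\Lambda_1$ for $i\le q$. Since $\Lambda^*\subseteq[\Lambda,\Lambda]^*$, also $p^\theta\xi_j\in\Lambda_3$ for $j>d-q$.

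Take $x\in\Lambda_1\cup\Lambda_3$ with $r_M(x)>d^{1/10}D$. Then one of the events of Lemma~\ref{random} occurs for $p^{2\theta}x$, and $r_M(p^{2\theta}x)\ge r_M(x)-2d\theta$. These events depend only on $x$ modulo $M$, and there are $\ll p^{dD}$ possible classes. So our subalgebras form a proportion
\[
\ll p^{dD-d^{11/10}D/1200+d^2\theta/600}
\]
of the lattices of type $a$.

Multiply this by \eqref{type}. By \eqref{theta}, half of $\sum\eps(k_i,d)$ absorbs the term in $\theta$. The other half lets us sum over $a'$ as in Lemma~\ref{sandwich}. Each $a'$ comes from $\ll p^D$ types $a$. Hence
\[
\Sigma\ll N^{t-1}p^{-cm-d^{11/10}D/1200+O(dD)}.
\]
The geometric mean of this bound and \eqref{first} is $\ll N^{t-1}p^{-cm-du/40-dD}$. Sum over $M$ using Lemma~\ref{gauge}, and then over $m\ll N$. The result is $\ll N^bp^{-dD}$.
\end{proof}

Summing over $D$ shows that the set of all subalgebras has mass $\ll N^b$. We turn to the lower bound.

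Apply Lemma~\ref{vol} to lattices of the form $(E\cap L)+p^nL$ and let $n\to\infty$. This shows that the bracket satisfies the hypothesis of Lemma~\ref{span} with $\lambda=1$. Consequently
\begin{equation}\label{half}
\text{the brackets of $\lfloor d/2\rfloor$ generic elements span $\g$.}
\end{equation}
So there is $C\ge0$ such that, for a positive proportion of the bases $(y_j)$ of $L$, the brackets $[y_i,y_j]$ with $i,j\le d/2$ generate a lattice containing $p^CL$.

Let $m\le N/(3d)$ run over the multiples of a suitable fixed integer. Choose an integral point $\chi\in m\cP_0$; there are $\gg m^f$ of these. Choose a type $a\in[m,2m]^d$ all of whose $k_i$ are optimal; there are $\gg m^{t-1}$ of these. Note that $a_j=m$ for $j\le d/2$.

For each $M\in K\chi(p)L$, a positive proportion of the lattices $\Lambda$ of type $a$ relative to $M$ satisfy
\[
p^{2m+C}M\subseteq[\Lambda,\Lambda]\subseteq p^{2m}M\subseteq\Lambda\subseteq p^mM.
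\]
These are subalgebras, and each determines $m$, $M$, $\chi$ and $a$ up to boundedly many possibilities. As the weights of $\chi$ are at most $m$, multiplication by a fixed power of $p$ moves them into $L$. Each choice of $(m,\chi,a)$ then contributes mass $\gg p^{\rho(\chi)-cm}=1$. The total mass is therefore $\gg N^{f+t}=N^b$.

We have shown that $\sum_{\ell(\Lambda)\le N}p^{-\alpha\ell(\Lambda)}\asymp N^b$. Hence $\zeta_L(s)\asymp(s-\alpha)^{-b}$ as $s$ decreases to $\alpha$. Since $\zeta_L$ is rational in $p^{-s}$ with non-negative coefficients, no pole on the line $\operatorname{Re}s=\alpha$ has order greater than $b$. The estimate for the number of subalgebras follows by partial fractions. This proves Theorem~\ref{main}.

\section{Applications}\label{appl}

\subsection{Subgroup growth}
We prove Theorem~\ref{groups}, using the following facts from \cite[Chapters 3, 4 and 9]{DDMS}. Let $\cG_1=\exp L$ be uniform. Its open uniform subgroups correspond, preserving the index, to the powerful subalgebras of finite index in $L$. Every open subgroup of $\cG_1$ has rank at most $d$, and has a characteristic uniform subgroup of bounded index.

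Take $\cG_1$ open and normal in $\cG$. The subgroups $\exp(p^2\Lambda)$, for $\Lambda\le L$, give the lower bound. For the upper bound, attach to each open subgroup $H$ such a characteristic subgroup $H_0=\exp\Lambda$ of $H_1=H\cap\cG_1$. Then $\Lambda$ is $H$-invariant, and $|\cG:H|\asymp p^N$ with $N=\ell(\Lambda)$.

Suppose that $H\le\cG_1$. Then $\log H\subseteq p^{-C}\Lambda$ for a fixed $C$, and this lattice has measure $\ll p^{-N}$. So all the subgroups $H$ belonging to $\Lambda$ lie in boundedly many cosets of $H_0$, and there are boundedly many of them. This settles the case where $\cG$ is uniform.

Now let $\g$ be simple. Factoring out a finite central subgroup changes the count by a bounded factor, so we may assume $\cG\le G(\Qp)$. Let $\cU$ be the set of $g\in\cG$ all of whose eigenvalues $z$ on $\g$ satisfy $v_p(z-1)\ge2$. It is open and compact, and we shrink $\cG_1$ so that $\cU$ is a union of cosets. On $\cU$ the logarithm is injective and a local analytic isomorphism. The preceding argument therefore applies to all $H\subseteq\cU$. It remains to show that the other subgroups are negligible.

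\smallskip\noindent\emph{Each $\Lambda$ belongs to at most $(N+2)^{O_L(1)}p^N$ subgroups $H$.} We follow the method of Shalev \cite{Sh}. There are boundedly many choices for $H_1$ and $H\cG_1$. The subgroups with the same data as $H$ give complements to $P=N_{\cG_1}(H_1)/H_1$ in $P\rtimes F$, where $F=H/H_1$ has bounded order. The $p$-group $P$ has order at most $p^N$, rank at most $d$ and derived length $O(\log(N+2))$. Each factor $A$ of its derived series has $|H^1(F,A)|\le|F|^{d|F|}$ for any action, so $|Z^1(F,A)|\ll|A|$. Lifting complements through the series gives the claim.

\smallskip\noindent\emph{Each $g\in\cG\setminus\cU$ fixes $\ll p^{(\alpha-3)N}$ subalgebras of index $p^N$, uniformly in $g$.} Decompose $\g=\g_0\oplus\g_1$ according to whether the eigenvalues of $g$ satisfy $v_p(z-1)\ge2$ or not. The resultant of the two factors of the characteristic polynomial has valuation at most $2d^2$. So a $g$-invariant lattice $\Lambda$ contains $(\Lambda\cap\g_0)\oplus(\Lambda\cap\g_1)$ with bounded index.

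Both summands have dimension at least $\sqrt d/2$. Indeed, $\dim\g_0$ is at least the absolute rank, and $\g_1+[\g_1,\g_1]$ is a non-zero ideal, hence all of $\g$.

Proposition~\ref{key} deals with the subalgebras having $D(\Lambda)\ge4N/(\gamma d)$. For the others $dD=O(N)$, and $md\ge N/3$ for a minimising pair $(M,m)$. Repeat the proof of \eqref{first}, applying Birkhoff's formula in $\g_0$ and $\g_1$ separately. Now every $\nu_i$ is at most $d-\sqrt d/2$, so \eqref{E1} gives $\eps(k_i,\nu_i)\ge\sqrt d\,\nu_i/20$. Thus the term $\beta(\ell(C)-\ell(A))$ in \eqref{birk} may be replaced by $(\beta-\sqrt d/20)(\ell(C)-\ell(A))$. After summing over $M$ with Lemma~\ref{gauge}, we find at most
\[
(N+2)^{O_L(1)}p^{\alpha N-\sqrt d\,N/60+O(N)}
\]
subalgebras. This proves the claim.

\smallskip
If $H\not\subseteq\cU$, then $\Lambda$ is fixed by a whole coset $gH_0\subseteq\cG\setminus\cU$, of measure $\gg p^{-N}$. Integrating the second claim over $g$ leaves $\ll p^{(\alpha-2)N}$ such $\Lambda$. By the first claim they account for at most $(N+2)^{O_L(1)}p^{(\alpha-1)N}$ subgroups. Theorem~\ref{groups} follows.

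\subsection{The least growth in a given dimension}
We prove Corollary~\ref{least}. If $\g$ is semisimple, then $\alpha\ge\alpha_0(d)$, with equality exactly when $c=0$, that is, when $\g$ is anisotropic.

Otherwise $\g$ has a non-zero abelian ideal $\mathfrak a$. Then $L_m=L+p^{-m}(L\cap\mathfrak a)$ is a subalgebra of $\g$, and every lattice between $p^{2m}L_m$ and $p^mL_m$ is a subalgebra of $L$. For each $k$ this gives at least $p^{mk(d-k)}$ subalgebras of index $p^{m(d+k-\dim\mathfrak a)}$. So the abscissa exceeds $\alpha_0(d)$.

Anisotropic algebras exist in every dimension $d\ge14$: take direct sums of the algebras $\mathfrak{sl}_1(\Delta)$ of dimensions $3$ and $8$. For groups, the lower bound comes from the subgroups $\exp(p^2\Lambda)$ of an open uniform subgroup, and it is attained by Theorem~\ref{groups}.

\subsection{Lie rings over the integers}
We prove Theorem~\ref{global}. Write $L_p=\Zp\otimes L$, $\Lambda'=[\Lambda,\Lambda]$ and $\Lambda''=[\Lambda',\Lambda']$. In this subsection $\alpha$, $\beta$ and $c$ refer to the split form, and the estimates for varying $p$ are uniform in $p$.

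Every triple $\varsigma$ has $h(\varsigma)\le\alpha N(\varsigma)$, and equality occurs. Hence $\alpha^*>\alpha$, and the set $\mathcal S$ of maximising triples is finite. By Theorem~\ref{main}, each factor $\zeta_{L_p}(s)$ of the Euler product converges for $\operatorname{Re}s>\alpha$. We may therefore disregard finitely many primes.

\medskip\noindent\emph{Step 1: comparison with one prime.} The \emph{shape} of a lattice $\Lambda\subseteq L_p$ consists of the types of $\Lambda$ relative to $L_p$, of $\Lambda'$ relative to $\Lambda$ and of $\Lambda''$ relative to $\Lambda'$, together with the valuations of the elementary divisors of $\kappa$ on $\Lambda'$. It determines whether $\Lambda$ is a subalgebra.

As a function of a basis matrix of $\Lambda$, each entry of the shape is an integral linear combination of the orders of certain ideals of minors. These ideals are defined over $\Q$ and have no zeros on $\mathrm{GL}_d$. Principalise them by a morphism which is an isomorphism over $\mathrm{GL}_d$. For large $p$, Denef's formula (see \cite{De} and \cite[\S\S2--3]{dSG}) shows that the number of subalgebras of shape $\mathbf v$ is
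\[
\asymp\sum_{\mathbf v(u)=\mathbf v}c_{p,u}\,p^{H(u)}.
\]
Here $u$ runs over the vectors of non-negative integers, indexed by the boundary divisors, whose support defines a non-empty stratum. The functions $\mathbf v(u)$ and $H(u)$ are linear and independent of $p$. The factor $c_{p,u}\ll1$ is the number of $\mathbb F_p$-points of the stratum, divided by $p$ to the power of its dimension. The logarithmic index $\ell(u)$ is a linear form with positive coefficients.

By the theorems of Chebotarev and Lang--Weil, we can fix a large prime $p_0$ at which the algebra splits and every non-empty stratum has a point. Let $\mathbf v(u)$ be the shape of a subalgebra. For $j\ge1$ there are $\gg p_0^{jH(u)}$ subalgebras of $L_{p_0}$ of shape $j\mathbf v(u)$. Proposition~\ref{key} gives two conclusions. First, $H(u)\le\alpha\ell(u)$. Second, if $H(u)\ge\alpha\ell(u)-2$ and $j$ is large, then one of these subalgebras has $D\le3j/(\gamma d)\le j/100$.

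\medskip\noindent\emph{Step 2: rounding.} For such a subalgebra and a minimising pair $(M,m)$ we have
\[
\Lambda\subseteq p_0^{m-D}M,\qquad p_0^{2m+D}M\subseteq\Lambda'\subseteq p_0^{2m-2D}M.
\]
Up to errors of at most $5D+O_L(1)$, all entries of the type of $\Lambda''$ relative to $\Lambda'$ are $2m$, the valuations of the elementary divisors of $\kappa$ on $\Lambda'$ are $4m$, and the entries of the type of $\Lambda'$ relative to $\Lambda$ are at most $m$. But all these numbers are multiples of $j$. So for some integer $n\ge0$ the corresponding entries of $\mathbf v(u)$ are equal to $n$, equal to $2n$, and at most $n/2$, respectively.

Now let $p$ be any large prime, and $\Lambda\le L_p$ a subalgebra of shape $\mathbf v(u)$. Then $M=p^{-n}\Lambda'$ is a Lie lattice with unimodular Killing form, and
\begin{equation}\label{exact}
p^nM\subseteq\Lambda\subseteq p^mM\cap L_p,\qquad m=\lceil n/2\rceil.
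\end{equation}
A Lie lattice with unimodular Killing form is the Lie algebra of an adjoint semisimple group scheme \cite{Va}, and hyperspecial subgroups are conjugate under the adjoint group \cite[\S2.5]{Ti}. Hence $M\in K\chi(p)L_p$ for a unique dominant coweight $\chi$ fixed by Frobenius. This set has $p^{\rho(\chi)}(1+O_L(p^{-1}))$ elements.

\medskip\noindent\emph{Step 3: the Euler product.} Fix $N\ge1$. By Steps 1 and 2, all but $\ll_Np^{\alpha N-2}$ subalgebras of index $p^N$ satisfy \eqref{exact}, and only finitely many pairs $(n,\chi)$ occur. By \eqref{birk} and Lemma~\ref{gauge}, a given pair accounts for $\ll_Np^{\alpha N+E}$ of them, where
\[
E=\rho(\chi)+\beta nd-(\alpha+\beta)(md+u_m(\chi))\le-\beta d(2m-n)-\tfrac d{10}u_m(\chi).
\]
Thus $E\le-2$ unless $n=2m$ and all weights of $\chi$ are at most $m$.

In the remaining case, $m$, $\chi$ and the conjugate partition of $p^mM/\Lambda$ form a Frobenius-fixed triple $\varsigma$ with $N(\varsigma)=N$. Each such triple gives $p^{h(\varsigma)}(1+O_L(p^{-1}))$ pairs $(M,\Lambda)$, and every $\Lambda$ so obtained is a subalgebra of $L_p$.

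If $\varsigma\in\mathcal S$, then $h(\varsigma)>\alpha N(\varsigma)-1$, which forces $k_1<d/2$. By \eqref{half}, all but a proportion $O_L(p^{-1})$ of its pairs then have $\Lambda'=p^{2m}M$. For these, $\Lambda$ determines both $M$ and $\varsigma$.

The terms of $\zeta_{L_p}(s)$ with $N$ large are controlled by $H(u)\le\alpha\ell(u)$, since only polynomially many $u$ have $\ell(u)=N$. We conclude that, for some $\epsilon>0$ and $\operatorname{Re}s>\alpha^*-\epsilon$,
\[
\zeta_{L_p}(s)=1+\sum_{\substack{\varsigma\in\mathcal S\\ \text{fixed by Frobenius}}}p^{h(\varsigma)-N(\varsigma)s}+O_L(p^{-1-\epsilon}).
\]
Choose a representative $\varsigma$ of each Galois orbit on $\mathcal S$, and let $F_\varsigma$ be the fixed field of its stabiliser. Then $\prod_p\zeta_{L_p}(s)$ is the product of the $b^*$ Dedekind zeta functions $\zeta_{F_\varsigma}(N(\varsigma)s-h(\varsigma))$ and an Euler product which converges absolutely for $\operatorname{Re}s>\alpha^*-\epsilon$, after decreasing $\epsilon$. The latter does not vanish at $\alpha^*$. So the only pole in this half-plane is at $\alpha^*$, and it has order $b^*$. Delange's Tauberian theorem completes the proof.

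\end{document}
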